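\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Conf}{\operatorname{Conf}_2^{\Delta}}
\newcommand{\rc}{\operatorname{rc}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title{The complexity of embedding a complex in twice its dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $n$-dimensional simplicial complex that embeds into $\R^{2n}$ may have only very complicated embeddings. For $n\ge 3$, Freedman and Krushkal showed that a complex with $N$ simplices can require exponentially many linear pieces, and that $O(\exp(N^{4+\varepsilon}))$ pieces always suffice. We prove that the true growth rate is $2^{\Theta(N^2)}$. The same rate governs the ratio of Lipschitz constant to thickness. It also gives the finest scale down to which an embeddable complex can obey the angular discontinuity bound of a nonembeddable one.
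\end{abstract}

\maketitle

\section{Introduction}

A simplicial complex of dimension $n$ can always be placed in $\R^{2n+1}$ with flat simplices that do not cross. In $\R^{2n}$ there may be no embedding at all, as van Kampen~\cite{vK} and Flores~\cite{Flores} showed for the $n$-skeleton of the $(2n+2)$-simplex. For $n\ge3$, the complexes that embed into $\R^{2n}$ were characterized by van Kampen, Shapiro~\cite{Shapiro}, and Wu~\cite{Wu}, and their criterion can be checked in polynomial time~\cite{MTW}. It does not say how complicated an embedding has to be. Above dimension $2n$ this question was taken up by Gromov and Guth~\cite{GG}, whose bounds are polynomial. Freedman and Krushkal~\cite{FK} discovered that in dimension exactly $2n$ no polynomial bound is possible.

The \emph{refinement complexity} of $K$ is the least number of simplices in a subdivision of $K$ on which some embedding $K\to\R^{2n}$ is linear. Let $\rc_n(N)$ be its maximum over all embeddable complexes of dimension at most $n$ with at most $N$ simplices. Freedman and Krushkal proved for $n\ge3$ that
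\[
2^{cN}\le \rc_n(N)\le O\big(e^{N^{4+\varepsilon}}\big),
\]
and they left the actual growth rate open. To our knowledge neither bound has been improved. Here we improve both, so that they meet.

\begin{theorem}\label{thm:main}
For every $n\ge3$ there are $c,C>0$ such that $2^{cN^2}\le \rc_n(N)\le 2^{CN^2}$ for all large $N$.
\end{theorem}

For parts (ii) and (iii) of Theorem~\ref{thm:lower} below we take a point of view that Adams, Frick, Harrison, Sadovek, and Superdock~\cite{AFHSS} developed for complexes that do not embed, and apply it to complexes that do. A function $f\colon K\to\R^{2n}$, not necessarily continuous, is \emph{almost injective} if disjoint simplices have disjoint images. If it is also continuous, it is an \emph{almost embedding}. Such a function has a scale-invariant test function
\[
\Phi_f(x,y)=\frac{f(x)-f(y)}{\|f(x)-f(y)\|},
\]
defined when $x$ and $y$ lie in disjoint simplices. Let $\alpha_\rho(f)$ be the supremum of the angles between values of $\Phi_f$ at arguments at most $\rho$ apart. In~\cite{AFHSS}, a test function with small oscillation is turned into a continuous equivariant map by means of metric thickenings. For the van Kampen--Flores complex no such map exists, and so $\alpha_\rho(f)\ge\arccos(\frac{-1}{2n})$ for all $\rho>0$.

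For an embeddable complex such maps do exist. We construct complexes for which all of them have enormous degree on a certain sphere. The angle bound of~\cite{AFHSS} then persists down to an extremely small scale. Below, the \emph{thickness} $\kappa(f)$ is the least distance between the images of two disjoint simplices.

\begin{theorem}\label{thm:lower}
Let $n\ge3$. For every $m\ge1$ there is an $n$-complex $K_m$ with $O(m)$ simplices and bounded vertex degrees that has a PL embedding into $\R^{2n}$, and such that:
\begin{enumerate}
\item[(i)] a subdivision on which an almost embedding $K_m\to\R^{2n}$ is linear has at least $2^{m^2/2}$ simplices;
\item[(ii)] if $f\colon K_m\to\R^{2n}$ is almost injective and $\alpha_\rho(f)<\arccos(\frac{-1}{2n})$, then $\rho\le C\,2^{-m^2/(2n-1)}$;
\item[(iii)] every Lipschitz almost embedding $f\colon K_m\to\R^{2n}$ satisfies $\Lip(f)\ge c\,2^{m^2/(2n-1)}\kappa(f)$.
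\end{enumerate}
\end{theorem}

All three bounds are optimal up to the constant in the exponent, even among complexes of unbounded degree.

\begin{theorem}\label{thm:upper}
Let $n\ge3$, and let $K$ be a complex of dimension at most $n$ with $N$ simplices that embeds into $\R^{2n}$. Then $K$ has an embedding $f$ that is linear on a subdivision with at most $2^{CN^2}$ simplices and satisfies $\Lip(f)\le 2^{CN^2}\kappa(f)$. In particular, $\alpha_\rho(f)\le 2^{O(N^2)}\rho$.
\end{theorem}

Theorem~\ref{thm:main} follows from Theorems~\ref{thm:lower}(i) and~\ref{thm:upper}.

The examples of~\cite{FK} extract an odd linking number from the van Kampen--Flores complex and double it repeatedly along a mapping telescope. We keep both ideas, but we use a single doubling chain $m$ times. The constraints on an equivariant map are indexed by \emph{pairs} of cycles. One cycle with coefficients $1$ and $2^m$ can therefore be tested against $m$ other cycles, and each test multiplies a degree by $2^m$. Identifying suitable pairs of points feeds the output of each test into the next. For the upper bound we follow the plan of~\cite{FK}, which is to solve van Kampen's linear system and then perform Whitney moves. The exponent $2$ comes from the sparsity of that system.

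Section~\ref{sec:background} collects the classical tools. We build the complexes $K_m$ and prove Theorem~\ref{thm:lower} in Section~\ref{sec:lower}, and we prove Theorem~\ref{thm:upper} in Section~\ref{sec:upper}.

\section{Background and preliminaries}\label{sec:background}

\subsection*{General}
We fix $n\ge3$. The constants $c$ and $C$, and those implicit in $O(\cdot)$ and in the word ``bounded'', depend only on $n$. Complexes are finite and have dimension at most $n$. A complex with vertex set $V$ is realized in $\R^V$ with its vertices at the standard basis vectors, and it carries the Euclidean metric. Maps are continuous, whereas functions need not be. We refer to~\cite{RS} for regular neighborhoods.

\subsection*{Deleted products and degrees}
The \emph{deleted product} $\Conf(K)$ is the union of the cells $\sigma\times\tau$ over all pairs of disjoint simplices of $K$. The group $\Z/2$ acts on it by swapping the factors, and it acts on $\R^{2n}$ antipodally.

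Let $\Psi$ be an equivariant map from the $(2n-1)$-skeleton of $\Conf(K)$ to $S^{2n-1}$. For disjoint oriented $n$-simplices $\sigma$ and $\tau$, write $\deg_\Psi(\sigma,\tau)$ for the degree of $\Psi$ on $\partial(\sigma\times\tau)$. It is zero if $\Psi$ extends over $\sigma\times\tau$. We need two facts.
\begin{itemize}
\item[(D1)] If $Z$ and $Y$ are integral $n$-cycles with disjoint supports, then
\[
\sum_{\sigma,\tau}Z(\sigma)\,Y(\tau)\deg_\Psi(\sigma,\tau)=0,
\]
because $\partial(Z\times Y)=0$.
\item[(D2)] Modulo $2$, the degrees form a $2n$-cochain on $\Conf(K)/(\Z/2)$ whose cohomology class does not depend on $\Psi$. This class is the mod $2$ van Kampen obstruction.
\end{itemize}

\subsection*{Finger moves}
We call a PL map $g\colon K\to\R^{2n}$ \emph{generic} if it is injective except for finitely many transverse double points, each between the interiors of two different $n$-simplices. For disjoint $n$-simplices, the intersection number $g(\sigma)\cdot g(\tau)$ equals $\pm\deg_{\Phi_g}(\sigma,\tau)$.

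Let $\sigma$ be an $n$-simplex and let $\eta$ be an $(n-1)$-simplex disjoint from it. A \emph{finger move} of $\sigma$ around $\eta$ joins $g(\sigma)$ by a thin tube to a small $n$-sphere that links $g(\eta)$. It creates one double point with each $n$-simplex containing $\eta$, and no others. The cochain $\tau\mapsto g(\sigma)\cdot g(\tau)$ changes by $\pm\delta\eta^*$, and either sign can be chosen.

\begin{theorem}[van Kampen, Shapiro, Wu; see~\cite{FKT}]\label{thm:vksw}
For $n\ge3$ the following are equivalent: $K$ embeds into $\R^{2n}$; $K$ has a PL embedding into $\R^{2n}$; $K$ has an almost embedding into $\R^{2n}$; every generic map can be changed by finger moves so that $g(\sigma)\cdot g(\tau)=0$ for all disjoint $n$-simplices $\sigma,\tau$.
\end{theorem}

\subsection*{The Whitney trick}
We use it in the following form; see~\cite[Chapter~5]{RS}.

\begin{lemma}\label{lem:whitney}
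Let $n\ge3$. Suppose two properly embedded PL $n$-discs in a PL $2n$-ball meet only in two interior points, transversely and with opposite signs. Then the first disc can be properly re-embedded, keeping its boundary fixed, so that it misses the second.
\end{lemma}

As usual, this allows one to remove from a generic map any two double points of opposite sign that belong to the same pair of simplices, without creating new ones.

\section{Complexes that force large degrees}\label{sec:lower}

\subsection{Circuit complexes}
A \emph{circuit} is a list of variables. Each variable is either an \emph{input} or is defined by an equation $x=x'$ or $x=x'+x''$ in terms of distinct earlier variables. We require that every variable occur in at most four equations. Each variable computes an integral linear form in the inputs.

\begin{lemma}\label{lem:circuit}
For every circuit with $s$ variables there is an $n$-complex $P$ with $O(s)$ simplices and bounded vertex degrees, together with pairwise disjoint oriented $n$-simplices $p_x$, one for each variable $x$, such that:
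\begin{enumerate}
\item[(a)] $H^n(P;\Z)$ is the free abelian group on the inputs, and the cochain $p_x^*$ represents the form computed by $x$;
\item[(b)] for every input $u$ there is an $n$-cycle $Z_u$ such that $Z_u(p_x)$ is the coefficient of $u$ in that form;
\item[(c)] $P$ has a PL embedding into $\R^{2n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an oriented PL $n$-sphere with five facets, no two of which meet or are joined by an edge. Take a copy $S_x$ for each variable, and let $p_x$ be one of the five facets. For each equation, remove the interior of one of the other four facets from each of the two or three spheres involved. Identify the resulting boundaries simplicially, so that the boundary orientation coming from the left side of the equation is opposite to those coming from the right side. This gives a simplicial complex $P$.

The group $H^n(P;\Z)$ is generated by the $n$-simplices, with one relation for each $(n-1)$-simplex. The interior ridges of the punctured sphere $S_x$ make all of its facets equal. The ridges of the identified boundaries impose the equations of the circuit. This proves (a), and (b) follows from $H_n(P;\Z)=\operatorname{Hom}(H^n(P;\Z),\Z)$.

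For (c), represent each equation by two or three $n$-discs with a common boundary, and each variable by a small $n$-sphere. Embed all of these disjointly in $\R^{2n}$. Join the sphere of each variable to its discs by thin tubes along disjoint generic arcs. The codimension is at least two, so each tube can be made compatible with the prescribed orientations. The result is PL homeomorphic to $P$.
\end{proof}

\subsection{The complexes $K_m$}
Put $M=2^m$. We consider tensors $\xi\otimes\zeta$, where $\xi$ is a linear form in $z,a_0,\dots,a_m$ and $\zeta$ is a linear form in $y_1,\dots,y_m,b_0,\dots,b_m$. Let $E$ consist of the tensors
\[
\beta_j=(z+a_j)\otimes(y_j+b_j),\qquad
\gamma_j=(Mz+a_{j-1})\otimes(y_j+b_{j-1})\qquad(1\le j\le m),
\]
together with the auxiliary tensors
\[
z\otimes b_j\ \ (0\le j\le m),\qquad a_j\otimes y_j,\ \ a_{j-1}\otimes y_j\ \ (1\le j\le m),\qquad a_m\otimes b_m .
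\]
We record which members of $E$ involve certain monomials:
\begin{equation}\label{eq:occur}
\begin{aligned}
&z\otimes y_j &&\text{occurs only in $\beta_j$ and $\gamma_j$, with coefficients $1$ and $M$;}\\
&a_j\otimes b_j\ \ (1\le j<m) &&\text{occurs only in $\beta_j$ and $\gamma_{j+1}$, with coefficients $1$ and $1$;}\\
&a_0\otimes b_0 &&\text{occurs only in $\gamma_1$, with coefficient $1$.}
\end{aligned}
\end{equation}
In the sum $\sum_j(M^j\beta_j-M^{j-1}\gamma_j)$ the terms $z\otimes y_j$ cancel, and the terms $a_j\otimes b_j$ telescope to $M^ma_m\otimes b_m-a_0\otimes b_0$. All other terms are auxiliary. Hence there are integers $t_e$ with
\begin{equation}\label{eq:relation}
a_0\otimes b_0+\sum_{e\in E}t_e\,e=0,\qquad t_{\gamma_1}=-1 .
\end{equation}

The form $Mz$ is computed from $z$ by $m$ doublings, each consisting of a copy and an addition. Chains of copies make $z$ and $Mz$ available $O(m)$ times. So one circuit with $O(m)$ variables computes the first factors of all the tensors in $E$ and of $a_0\otimes b_0$, each at its own variable. A second such circuit computes the second factors. Let $P$ and $Q$ be the complexes given by Lemma~\ref{lem:circuit}. Let $p_e\subset P$ and $q_e\subset Q$ be the simplices that represent the two factors of $e\in E$, and let $p_0$ and $q_0$ be those for $a_0\otimes b_0$.

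Let $F$ be the $n$-skeleton of the $(2n+2)$-simplex. Fix disjoint $n$-simplices $\sigma_0,\tau_0$ of $F$, and call the remaining vertex $v$. The complex $K_m$ is obtained in two steps.
\begin{enumerate}
\item From $P\sqcup F\sqcup Q$ remove the interiors of $p_0,\sigma_0,\tau_0,q_0$. Identify $\partial p_0$ with $\partial\sigma_0$, and $\partial q_0$ with $\partial\tau_0$. Call the result $L$.
\item For each $e\in E$, subdivide $p_e$ and $q_e$ by coning from their barycenters, and identify the two barycenters. The result is $K_m$.
\end{enumerate}
It has $O(m)$ simplices and bounded vertex degrees.

\begin{lemma}\label{lem:embeds}
There is a generic map $g\colon L\to\R^{2n}$ whose only double points are between $p_e$ and $q_e$ for $e\in E$, with $g(p_e)\cdot g(q_e)=t_e$. Moreover, $K_m$ has a PL embedding into $\R^{2n}$.
\end{lemma}

\begin{proof}
Embed $P$ and $Q$ into disjoint balls. By~\eqref{eq:relation} and Lemma~\ref{lem:circuit}(a), the cochain $p_0^*\otimes q_0^*+\sum_e t_e\,p_e^*\otimes q_e^*$ vanishes in $H^n(P)\otimes H^n(Q)$. It therefore lies in
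\[
\delta C^{n-1}(P)\otimes C^n(Q)+C^n(P)\otimes\delta C^{n-1}(Q).
\]
So finger moves between $P$ and $Q$ realize it as the cochain of intersection numbers, while $P$ and $Q$ each remain embedded. After the Whitney trick, the only double points are $|t_e|$ points between $p_e$ and $q_e$ for each $e\in E$, and a single point $x$ between $p_0$ and $q_0$.

Choose small $n$-simplices $s$ and $s'$ around $x$ in the images of $p_0$ and $q_0$. Their convex hull is the ball $x*\partial s*\partial s'$, and it meets the image only in $s\cup s'$. Now $F$ without the interiors of $\sigma_0$ and $\tau_0$ is a subcomplex of $v*\partial\sigma_0*\partial\tau_0$. Hence it embeds linearly into this ball, with $\partial\sigma_0$ going to $\partial s$ and $\partial\tau_0$ going to $\partial s'$. Substitute it for $s\cup s'$. What is left of $p_0$ and $q_0$ is a pair of collars, so the new domain is PL homeomorphic to $L$, by a homeomorphism that fixes every $p_e$ and $q_e$. This gives $g$.

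We may assume that the barycenters of $p_e$ and $q_e$ are not double points. Join their images by disjoint arcs that otherwise miss $g(L)$. Drag a tiny neighborhood of the barycenter of $p_e$ along its arc until the two barycenters have the same image. We obtain a map of $K_m$ in which any two points with the same image lie in the open star of one identified vertex. This is an almost embedding, and Theorem~\ref{thm:vksw} applies.
\end{proof}

\subsection{Degrees of equivariant maps}
Disjoint simplices of $L$ have disjoint images in $K_m$, unless they are $p_e$ and $q_e$ for some $e\in E$. So all of $\Conf(L)$, except the interiors of the cells $p_e\times q_e$ and $q_e\times p_e$, maps equivariantly into $\Conf(K_m)$. In particular,
\[
\Sigma=\partial(p_{\beta_m}\times q_{\beta_m})
\]
is a $(2n-1)$-sphere in $\Conf(K_m)$. It consists of a bounded number of cells.

\begin{proposition}\label{prop:degree}
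Every equivariant map $\Conf(K_m)\to S^{2n-1}$ has degree at least $2^{m^2}$ in absolute value on $\Sigma$.
\end{proposition}

\begin{proof}
Pull the map back to a map $\Psi$ on the $(2n-1)$-skeleton of $\Conf(L)$, and put $d_e=\deg_\Psi(p_e,q_e)$. The degrees on all other unordered pairs of simplices vanish.

Write $Z_u$ and $Y_u$ for the cycles of Lemma~\ref{lem:circuit}(b) in $P$ and $Q$. For $j\ge1$, the cycles $Z_z$ and $Z_{a_j}$ do not use $p_0$, and $Y_{y_j}$ and $Y_{b_j}$ do not use $q_0$. So these are cycles of $L$, and those from $P$ are disjoint from those from $Q$. Apply (D1) to the pairs $(Z_z,Y_{y_j})$ and $(Z_{a_j},Y_{b_j})$. By~\eqref{eq:occur} we obtain
\[
d_{\beta_j}+M d_{\gamma_j}=0\quad(1\le j\le m),\qquad d_{\beta_j}+d_{\gamma_{j+1}}=0\quad(1\le j<m).
\]
Hence $d_{\gamma_{j+1}}=Md_{\gamma_j}$, and
\[
d_{\beta_m}=-M^m d_{\gamma_1}=-2^{m^2}d_{\gamma_1}.
\]

It remains to show that $d_{\gamma_1}$ is odd. Define a chain map $\phi$ from $F$ to $L$, modulo $2$, by
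\[
\phi(\sigma_0)=Z_{a_0}-p_0,\qquad \phi(\tau_0)=Y_{b_0}-q_0,
\]
and by the identity on all other simplices. It sends disjoint simplices to chains with disjoint supports.

An $(n-1)$-simplex and an $n$-simplex of $F$ that are disjoint leave exactly two vertices unused. So the sum of $\sigma\times\tau$ over all unordered pairs of disjoint $n$-simplices of $F$ is a mod $2$ cycle in $\Conf(F)/(\Z/2)$. Therefore $\sum\phi(\sigma)\times\phi(\tau)$ is a mod $2$ cycle in $\Conf(L)/(\Z/2)$. It contains $p_e\times q_e$ with coefficient $Z_{a_0}(p_e)Y_{b_0}(q_e)$. By~\eqref{eq:occur}, this coefficient is $1$ for $e=\gamma_1$ and $0$ otherwise.

Thus $\deg_\Psi$ evaluates to $d_{\gamma_1}$ on this cycle. For the map $g$ of Lemma~\ref{lem:embeds}, $\deg_{\Phi_g}$ evaluates to $t_{\gamma_1}=-1$. By (D2) the two values agree modulo $2$.
\end{proof}

\subsection{From functions to equivariant maps}
The next lemma is the thickening argument of~\cite{AFHSS} carried out at a fixed scale. The constant in it goes back to Dubins and Schwarz~\cite{DS}.

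\begin{lemma}\label{lem:thicken}
Let $f\colon K\to\R^{2n}$ be almost injective, and suppose that $\alpha_\rho(f)<\arccos(\frac{-1}{2n})$. Then there is an equivariant map $h\colon\Conf(K)\to\R^{2n}\setminus\{0\}$ that is linear on a triangulation dividing each $(2n-1)$-cell into $O(\rho^{-(2n-1)})$ simplices.
\end{lemma}

\begin{proof}
We have $\rho<2$, since $(x,y)$ and $(y,x)$ are at most $2$ apart. Take an edgewise subdivision of $K$ of order $O(1/\rho)$, and subdivide the resulting product cells barycentrically. This gives an invariant triangulation of $\Conf(K)$ with mesh at most $\rho$ and with the stated number of simplices.

Send a point $\sum\lambda_iw_i$ of a simplex with vertices $w_i$ to the probability measure $\sum\lambda_i\delta_{\Phi_f(w_i)}$. This is a continuous equivariant map to the Vietoris--Rips metric thickening~\cite{AAF} of $S^{2n-1}$ at scale $\alpha_\rho(f)$. Let $h$ be its composition with the center of mass.

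Suppose that $h$ vanishes somewhere. By Carath\'eodory's theorem, $0=\sum_{i=0}^{2n}\mu_iu_i$ is a convex combination of unit vectors with $\langle u_i,u_j\rangle>-\frac1{2n}$. We may assume that $\mu_0\ge\frac1{2n+1}$, and clearly $\mu_0<1$. Taking the inner product with $u_0$ gives $0>\mu_0-\frac{1-\mu_0}{2n}\ge0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The complex $K_m$ embeds by Lemma~\ref{lem:embeds}. Suppose that $h\colon\Conf(K_m)\to\R^{2n}\setminus\{0\}$ is equivariant, and affine on each of $T$ convex cells that subdivide $\Sigma$. A generic ray from the origin meets the image of each cell at most once. So $h/\|h\|$ has degree at most $T$ in absolute value on $\Sigma$, and Proposition~\ref{prop:degree} gives $T\ge2^{m^2}$.

For (i), let $f$ be linear on a subdivision with $R$ simplices. Take $h(x,y)=f(x)-f(y)$, for which $T\le R^2$. For (ii), take $h$ from Lemma~\ref{lem:thicken}, for which $T=O(\rho^{-(2n-1)})$. Finally, (iii) follows from (ii) and the elementary estimate
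\begin{equation}\label{eq:angle}
\alpha_\rho(f)\le C\rho\,\Lip(f)/\kappa(f).\qedhere
\end{equation}
\end{proof}

\section{Efficient embeddings}\label{sec:upper}

Let $K$ be a complex with $N\ge2$ simplices that embeds into $\R^{2n}$. Fix a generic map $g_0$ that is linear on the simplices of $K$ and sends the vertices to integer points in general position, of size $N^{O(1)}$.

\subsection{Counting finger moves}
The following estimate uses a standard argument for integer linear systems; compare~\cite{GS}.

\begin{lemma}\label{lem:few}
Starting from $g_0$, at most $2^{O(N^2)}$ finger moves suffice to make the intersection numbers of all disjoint $n$-simplices vanish.
\end{lemma}

\begin{proof}
Let $\lambda(\sigma,\eta)$ be the signed number of moves of $\sigma$ around $\eta$. Each unordered pair of disjoint $n$-simplices gives an equation
\[
g_0(\sigma)\cdot g_0(\tau)+\sum_{\eta\subset\tau}\pm\lambda(\sigma,\eta)+\sum_{\eta\subset\sigma}\pm\lambda(\tau,\eta)=0 .
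\]
There are at most $N^2$ equations and at most $N^2$ unknowns. By Theorem~\ref{thm:vksw} there is an integer solution. Each row of the augmented matrix has at most $2n+3$ nonzero entries, all equal to $\pm1$. By Hadamard's inequality, all minors are at most $D=(2n+3)^{N^2/2}$ in absolute value.

Choose a maximal nonsingular square submatrix of the coefficient matrix, with determinant $\pm\Delta$ where $\Delta>0$. The equations outside its rows are redundant. Call the unknowns outside its columns free. Changing a free unknown by a multiple of $\Delta$ changes the non-free unknowns by integers. So there is an integer solution whose free unknowns lie in $[0,\Delta)$. By Cramer's rule its other unknowns are at most $(N^2+1)D$ in absolute value.
\end{proof}

\subsection{Removing the double points}
We now run the classical construction so that every move has bounded complexity and all moves of one kind happen simultaneously. The \emph{height} of a rational point is the largest absolute value of a numerator or denominator of its coordinates.

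\begin{proposition}\label{prop:construct}
Let $k\ge N$. Suppose that at most $k$ finger moves, starting from $g_0$, make the intersection numbers of all disjoint $n$-simplices vanish. Then $K$ has an embedding into $\R^{2n}$ that is linear on a subdivision with $k^{O(1)}$ simplices. The vertices of this subdivision, and their images, are rational points of height $k^{O(1)}$.
\end{proposition}

\begin{proof}
Call a polyhedron \emph{simple} if it is a union of boundedly many simplices whose vertices are rational of height $k^{O(1)}$. We use three observations.
\begin{itemize}
\item Intersecting, coning, or triangulating boundedly many simple polyhedra produces simple polyhedra.
\item Nonzero distances and angles between simple simplices are at least $k^{-O(1)}$. So a parameter that must be \emph{tiny} can be taken to be a negative power of $k$.
\item A \emph{generic} point below has to avoid $k^{O(1)}$ algebraic hypersurfaces of bounded degree. So it can be taken from a fixed rational grid of height $k^{O(1)}$.
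\end{itemize}
The construction has a bounded number of rounds. Each new piece is built from boundedly many grid points and pieces of earlier rounds. Hence all pieces will be simple.

\smallskip
\emph{Step 1: fingers.}
For a move of $\sigma$ around $\eta$, choose generic points $a\in g_0(\sigma)$, $b\in g_0(\eta)$, and $w\in\R^{2n}$. The broken lines $awb$ of the different moves are disjoint, and they meet $g_0(K)$ only at their ends.

Let $s$ be a tiny generic $n$-simplex around $a$ in $g_0(\sigma)$. Sweep $s$ by translation from $a$ to $w$. Then cone the translate to a point slightly beyond $b$ on the ray from $w$. This gives a thin $(n+1)$-ball that crosses $g_0(\eta)$ once. Replace $s$ by the rest of the boundary of this ball, and call $s$ a \emph{hole}. The sign of the move is that of the determinant formed by $b-w$ and the directions of $g_0(\sigma)$ and $g_0(\eta)$, so it can be prescribed by the choice of $w$. Doing this for all moves gives a generic map $g$ with $k^{O(1)}$ double points.

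\smallskip
\emph{Step 2: loops.}
Every double point belongs to two $n$-simplices. If these are disjoint, match it with a double point of the same two simplices that has the opposite sign. Otherwise match it with a common vertex. Join the matched points by an arc in the image of each of the two simplices.

We need the arcs to be simple polyhedra, to run through the interiors of the simplices, to avoid all other double points, and to be disjoint except at their ends. Up to a tiny error, each arc can be taken to follow at most two of the broken lines $awb$ and one segment in the flat simplex. The ends of that segment are among the points $a$, the points $b$, the double points of $g_0$, and the vertices. By genericity the segment contains no further point $a$. So it misses the other holes, provided that these were chosen tiny in Step~1. Since $n\ge3$, a generic perturbation meets the remaining requirements. Each pair of arcs now forms an embedded loop in $g(K)$.

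\smallskip
\emph{Step 3: discs.}
Cone each loop from a generic point. A cone point is unsuitable only if it lies on a line through a point of the loop and another point of $g(K)$ or of an earlier cone. Such points form a set of dimension at most $n+2<2n$. So the cones are embedded discs. They meet $g(K)$ only in their loops, and they meet each other only at images of vertices.

Let $X$ be $\R^{2n}$ with a tiny open cube removed around the image of each vertex. Inside each cube, $g(K)$ and the discs are cones from the center. Each disc meets $X$ in a disc $W$. If its loop passes through a vertex, then $W$ meets $\partial X$ in an arc. Otherwise $W$ lies in the interior of $X$. The discs $W$ are pairwise disjoint.

\smallskip
\emph{Step 4: local re-embeddings.}
Each $W$ touches only two flat simplices and at most four fingers. Triangulate a neighborhood of $W$ in $X$ with boundedly many simplices, so that its intersections with these pieces are subcomplexes and $W$ is a full subcomplex. Let $B$ be the simplicial $\varepsilon$-neighborhood of $W$, for a tiny $\varepsilon$. These regular neighborhoods are pairwise disjoint $2n$-balls. Each meets $g(K)$ in two proper $n$-discs $D_1$ and $D_2$, which are regular neighborhoods of the two arcs.

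If $W$ lies in the interior of $X$, then Lemma~\ref{lem:whitney} re-embeds $D_1$ in $B$ so that it misses $D_2$.

Otherwise we push the double point off the boundary, in the manner of van Kampen and of Penrose, Whitehead, and Zeeman~\cite{PWZ}. The frontier $A$ of $B$ in $X$ is a $(2n-1)$-ball, and $A\cap D_1$ and $A\cap D_2$ are disjoint proper $(n-1)$-discs in it. Identify $B$ with $A\times[0,1]$, and re-embed $D_i$ as $(A\cap D_i)\times[0,1]$. This does not change the map on $A$.

The triple $(B,D_1,D_2)$ has a triangulation of bounded size, so only finitely many isomorphism types occur. Fix one re-embedding for each type. After a small perturbation it is simplicial with respect to rational subdivisions. Transport it linearly to every triple of that type. Then all the re-embeddings consist of simple pieces.

\smallskip
\emph{Step 5: the subdivision.}
The part of $K$ that maps to $X$ is now properly embedded in $X$. Extend the map over the neighborhood of each vertex by coning from the center of its cube. This gives an embedding of $K$.

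It agrees with $g_0$ outside $k^{O(1)}$ simple simplices, and on each of these it is linear with simple image. Cut $K\subset\R^V$ by hyperplanes through their facets. Every simplex of $K$ has dimension at most $n$, so this produces $k^{O(1)}$ convex cells, and each vertex of a cell is determined by boundedly many of the hyperplanes. Triangulate the cells without new vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemma~\ref{lem:few} we may apply Proposition~\ref{prop:construct} with $k=2^{O(N^2)}$. The resulting embedding $f$ has $k^{O(1)}$ linear pieces. The bound on the heights gives $\Lip(f)\le k^{O(1)}$. It also shows that disjoint pieces of the image are at least $k^{-O(1)}$ apart, so $\kappa(f)\ge k^{-O(1)}$. The bound on $\alpha_\rho(f)$ follows from~\eqref{eq:angle}.
\end{proof}

\begin{remark}
The hypothesis $n\ge3$ is used both to embed $K_m$ and to prove Theorem~\ref{thm:upper}. For $n=2$ the van Kampen obstruction is incomplete~\cite{FKT}, and our results do not determine the growth of $\rc_2(N)$.
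\end{remark}

\end{document}
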